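\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\KK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\let\Re\relax\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Towers of vortices as limits of overhanging solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which vertical stacks of circular vortices resting on a shear flow are limits of thin-necked solitary water waves as the dimensionless gravity $g$ tends to zero. The vorticity function and the number of vortices are arbitrary. Such a tower is a limit if and only if the shear flow is unidirectional and none of the vortices is a local minimizer of the boundary speed among radial solutions. The construction is uniform in the number $N$ of vortices as long as $gN$ is small, and it produces overhanging waves whose height has the largest possible order $1/g$. This extends a theorem of D\'avila, del Pino, Musso and Wheeler for one disk and constant vorticity $0<\omega<1$, and shows that their range of $\omega$ is sharp.
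\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the problem}
We study two-dimensional gravity waves on an inviscid incompressible fluid above the flat bed $\mathcal B=\{x_2=-1\}$, in a frame moving with the wave. Units are chosen so that the depth and the surface speed at infinity equal one. Fix a vorticity function $\gamma\in C^{1,\sigma}_{\rm loc}(\R)$, $0<\sigma\le1$, and let $G(t)=\int_0^t\gamma$. The flow at infinity has stream function $U(x_2)$, where
\[
U''+\gamma(U)=0,\qquad U(0)=0,\qquad U'(0)=-1 .
\]
We assume that $U$ exists on $[-1,0]$, and call it \emph{unidirectional} if $U'<0$ on $[-1,0]$.

A \emph{solitary wave} with gravity $g>0$ consists of the region $\Omega$ between $\mathcal B$ and a simple $C^2$ curve $\mathcal S$, together with a solution $\Psi\in C^2(\overline\Omega)$ of
\begin{equation}\label{ww}
\left\{\begin{aligned}
-\Delta\Psi&=\gamma(\Psi)&&\text{in }\Omega,\\
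\Psi=0,\quad|\nabla\Psi|^2+2gx_2&=1&&\text{on }\mathcal S,\\
\Psi&=U(-1)&&\text{on }\mathcal B.
\end{aligned}\right.
\end{equation}
We require that $\mathcal S$ be a graph $x_2=\eta(x_1)$ for large $|x_1|$, and that $\eta$ and $\Psi-U$ tend to zero with two derivatives as $|x_1|\to\infty$. Elsewhere $\mathcal S$ may overhang.

Three objects appear in the limit $g\to0$. The first is the flow $U$ in the strip $S=\{-1<x_2<0\}$. The second is a \emph{vortex}. Let $V_a$ solve
\[
V_a''+r^{-1}V_a'+\gamma(V_a)=0,\qquad V_a(0)=a,\qquad V_a'(0)=0,
\]
and let $\mathcal A$ be the open set of those $a>0$ for which $V_a$ has a first zero $R(a)$ and
\[
q(a):=-V_a'(R(a))>0 .
\]
The functions $R$ and $q$ are continuous on $\mathcal A$. Moreover $V_a''(0)<0$, and $V_a'<0$ on $(0,R(a)]$ by \cite{GNN}. When $q(a)=1$, the function $V_a(|x|)$ satisfies the first two lines of \eqref{ww} with $g=0$ in a disk. By Serrin's theorem \cite{Se71} there are no other positive solutions in bounded domains.

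The third object is the \emph{hairpin} of Hauswirth, H\'elein and Pacard \cite{HHP}. With $\Sigma=\{\zeta=s+i\theta:|\theta|<\pi/2\}$, it is
\[
\Omega^H=\{i(\zeta+\sinh\zeta):\zeta\in\Sigma\}=\{|y_1|<\tfrac\pi2+\cosh y_2\},\qquad\psi^H=\Re\cosh\zeta .
\]

\subsection{Historical discussion}
For constant vorticity, waves resembling a disk placed on a layer of fluid were predicted by Teles da Silva and Peregrine \cite{TP} and computed by Vanden-Broeck \cite{VB94}. Stacks of several disks appear in the computations of \cite{VB95,DH}. Overhanging periodic waves were constructed by Hur and Wheeler \cite{HW} for weak gravity. Later results are due to Gon\c calves \cite{Go} and, by a computer-assisted continuation from flat water, to Cadiot and Haziot \cite{CH}. The global bifurcation theories of \cite{CSV,HaW,WW,CWZ} allow overhanging profiles, the last two for general vorticity, but do not show that they occur.

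The closest earlier work is that of D\'avila, del Pino, Musso and Wheeler \cite{DDMW}. For $\gamma\equiv\omega\in(0,1)$ and small $g$, they construct a solitary wave close to one disk joined to $S$ by a hairpin of size comparable to $g$. They propose non-constant vorticity as a possible extension, and single out vertical stacks as a harder problem for their method. For the related problem without gravity or bed, and with constant $\gamma$, chains of disks are obtained in \cite[Theorem 1.2]{DDMW} and by Cerezo, Fern\'andez and Mira \cite{CFM}.

On the side of nonexistence, solitary waves are known to be supercritical when the flow has no stagnation \cite{KLW}, and when they are waves of elevation with constant vorticity \cite{HaW}. Neither hypothesis is available below.

\subsection{Statement of the main result}
Let $N\ge1$ and let $a_1,\dots,a_N\in\mathcal A$ satisfy $q(a_j)=1$. Put $P_j=(0,2\sum_{i<j}R(a_i))$, and let $D_j$ be the disk of radius $R(a_j)$ with lowest point $P_j$ and center $C_j$. The \emph{tower} $(a_1,\dots,a_N)$ consists of $D_0=S$ with stream function $U$, and of the disks $D_j$ with stream functions $V_{a_j}(|x-C_j|)$. The following definition makes explicit the type of limit found in \cite{DDMW}.

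\begin{definition}\label{def}
Solitary waves $(\Omega_n,\Psi_n)$ with gravity $g_n\to0$ \emph{converge to the tower} if there are $P_{j,n}\to P_j$ and $\eps_{j,n}\to0$, $1\le j\le N$, with the following properties.
\begin{itemize}
\item[(i)] The sets $(\Omega_n-P_{j,n})/\eps_{j,n}$ and the functions $\eps_{j,n}^{-1}\Psi_n(P_{j,n}+\eps_{j,n}\,\cdot)$ converge locally in $C^1$ to $\Omega^H$ and $\psi^H$.
\item[(ii)] The horizontal segments across the necks through the $P_{j,n}$ cut $\Omega_n$ into pieces $\Omega_n^0,\dots,\Omega_n^N$, numbered upwards. The curves $\partial\Omega_n^j$ converge to $\partial D_j$ in the Hausdorff distance, and $\Psi_n|_{\Omega_n^j}$ converges uniformly to the stream function of $D_j$. Both converge uniformly in $C^2$ outside any neighborhood of $\{P_1,\dots,P_N\}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm1}
For any $\gamma$ and any tower $(a_1,\dots,a_N)$, the following are equivalent.
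\begin{itemize}
\item[(a)] For all small $g>0$ there is a solitary wave, even in $x_1$, and these waves converge to the tower as $g\to0$.
\item[(b)] Some sequence of solitary waves, not necessarily even, converges to the tower.
\item[(c)] $U$ is unidirectional, and no $a_j$ is a local minimum point of $q$.
\end{itemize}
\end{theorem}

Local minima need not be strict here. The condition on the vortices is one-sided: a vortex at a strict local maximum of $q$ can be used, although its linearized problem is degenerate.

Existence follows from a statement which is uniform in $N$. A compact interval $I\subset\mathcal A$ is \emph{admissible} if its endpoints can be labelled $a^-,a^+$, in either order, so that $q(a^-)<1\le q(a^+)$.

\begin{theorem}\label{thm2}
Let $U$ be unidirectional, let $\mathcal I$ be a finite family of admissible intervals, and let $\beta<1$. There are $c,C>0$ such that, whenever
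\[
g>0,\qquad 1\le N\le c/g,\qquad I_1,\dots,I_N\in\mathcal I,
\]
there are numbers $a_j\in I_j$ with $1-CgN\le q(a_j)<1$ and an even solitary wave with $N$ necks, of sizes
\begin{equation}\label{sizes}
\eps_j=\bigl(1+O((gN)^\beta)\bigr)\,g\sum_{i=j}^NR(a_i)^2 .
\end{equation}
As $gN\to0$, and uniformly in $j$, the $j$th neck converges to the hairpin as in Definition~\ref{def}(i). In the sense of (ii), the lowest piece converges to $(S,U)$, and the $j$th piece approaches a vertical translate of the vortex $V_{a_j}$.
\end{theorem}

Thus a fixed shear flow carries at least $\lfloor c/g\rfloor$ different overhanging solitary waves, and the tallest has height of order $1/g$. This order, and the order of the bound on $N$, are optimal, because \eqref{ww} forces $x_2\le1/(2g)$ on $\mathcal S$. We make no claim about the best constant $c$ or about uniqueness.

For $\gamma\equiv\omega>0$ we have $q(a)=\sqrt{\omega a}$ and $U'=-1-\omega x_2$. Hence a tower of $N$ disks of radius $R=2/\omega$ is a limit of solitary waves if and only if $\omega<1$, and in that case the construction gives $\eps_j\sim(N+1-j)R^2g$. For $N=1$ the existence part is the main theorem of \cite{DDMW}.

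\begin{remark}
If $\gamma>0$ on $(0,\infty)$, then $\mathcal A=(0,\infty)$ and $q(a)^2\le2G(a)$. So the smallest root of $q=1$, if there is one, is not a local minimum. A root exists when $\gamma$ lies between two positive constants, since then $q(a)\ge c\sqrt a$.

Several roots can also occur, and so can local minima. Let $V$ solve $-\Delta V=\omega+b$ in a small disk with zero boundary values. Here $b\ge0$ is a smooth radial bump of small mass, so concentrated that $V>2/\omega$ on its support. The relation $\gamma(V)=\omega+b$ defines a positive function $\gamma$, which we continue by $\omega$ for negative arguments and by a constant for large ones. Then $q(2/\omega)=\sqrt2$, $q(V(0))<1$ and $q(\infty)=\infty$. So $q=1$ has at least three roots, and $q$ has a local minimum value $q_0$. Replacing $\gamma$ by $\lambda q_0^{-2}\gamma(\lambda\,\cdot)$ makes this value equal to one, and makes $U$ unidirectional if $\lambda$ is small.
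\end{remark}

\subsection{Analogy with minimal and constant mean-curvature surfaces}
The hairpin corresponds to the catenoid \cite{Tr14}, and its use as a neck for water waves is due to \cite{DDMW}. That paper glues domains in the physical plane. We instead parametrize the fluid conformally, in the spirit of Traizet's method of opening nodes \cite{Tr02}. The strip and all the disks are conformal images of $\Sigma$, so their stream functions can be added without cut-offs and without disturbing the Dirichlet condition. The Bernoulli condition then determines the conformal map. The hairpins appear automatically, and no linear theory is needed for them.

The neck sizes are selected by a balancing formula, as for constant mean-curvature surfaces \cite{Ka,KKS}. A neck of size $\eps$ transmits the vertical force $\pi\eps$, and \eqref{sizes} says that each neck carries the weight of the fluid above it.

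\subsection{Outline of the paper}
Section~\ref{s:lin} treats the linearized problems in the disk and the strip. Section~\ref{s:app} introduces the approximate conformal map, Section~\ref{s:set} sets up the nonlinear problem, and Section~\ref{s:err} estimates the errors. Theorem~\ref{thm2} is proved in Section~\ref{s:proof} and Theorem~\ref{thm1} in Section~\ref{s:nec}.

\section{Linearization}\label{s:lin}
Increasing $\beta$ if necessary, assume that $(1+\sigma)\beta>1$. In particular $\beta>\frac12$. Fix $p\in(2,2/\beta)$ and let $\alpha=1-2/p$. We identify $\R^2$ with $\mathbb C$, and ``even'' refers to reflection in the vertical axis. The changes of unknown in this section are versions of the usual good unknown; compare \cite{WW,CWZ}.

\subsection{The disk}
For $a\in\mathcal A$ write $R=R(a)$, $\mu=R(a)q(a)$ and $\Phi=\Phi_a=V_a(Rr)$, where $r=|w|$ and $w$ lies in the unit disk $\D$. Thus $-\Delta\Phi=R^2\gamma(\Phi)$ and $\Phi'(1)=-\mu$. Let $X$ be the space of even $\phi\in W^{2,p}(\D)$ with $\phi|_{\partial\D}=0$, $\phi(0)=0$ and $\nabla\phi(0)=0$. Let $\PP$ denote harmonic extension from $\partial\D$, and define
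\[
L_a(\phi,\tau,\lambda)=-\Delta\phi-R^2\gamma'(\Phi)\phi-2R^2\gamma(\Phi)\bigl(\tau+\PP[-\partial_r\phi/\mu]\bigr)-\lambda\Xi_a,\qquad\Xi_a=\mathbf1_{\{r<1/2\}}\partial_2\Phi_a .
\]
A bar will denote the mean over the circle of radius $r$.

\begin{lemma}\label{l:disk}
{\rm(i)} If $\Delta v+R^2\gamma'(\Phi)v=0$ in $\D$, $\Phi'\partial_rv=\Phi''v$ on $\partial\D$, $v(0)=0$ and $\nabla v(0)=0$, then $v=0$.

{\rm(ii)} $L_a$ is an isomorphism from $X\times\R^2$ onto the even functions in $L^p(\D)$, depending continuously on $a$. If $L_a(\phi,\tau,\lambda)=f$, then $|\tau|\le C\int_0^1|\bar f|\,dr$, locally uniformly in $a$.
\end{lemma}

\begin{proof}
Let $\mathcal L_m=-\partial_r^2-r^{-1}\partial_r+m^2r^{-2}-R^2\gamma'(\Phi)$. Since $\mathcal L_1\Phi'=0$,
\begin{equation}\label{gs}
r\Phi'\,\mathcal L_m(\Phi'y)=-(r\Phi'^2y')'+(m^2-1)r^{-1}\Phi'^2y .
\end{equation}
(i) The mean $\bar v$ solves an ODE with zero initial data, so it vanishes. A Fourier coefficient of order $m\ge1$ has the form $\Phi'y$ with $y=O(r)$, $y'=O(1)$ and $y'(1)=0$. Multiplying \eqref{gs} by $y$ and integrating gives $y=0$.

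(ii) The map $(\phi,\tau,\lambda)\mapsto-\Delta\phi$ has index zero, and the other terms are compact. So it suffices to prove injectivity and the bound on $\tau$. Let $\hat\phi_m$ and $\hat f_m$ be the cosine coefficients, with the angle measured from the vertical. Put
\[
c_m=\tau\delta_{m0}-\hat\phi_m'(1)/\mu,\qquad v_m=\hat\phi_m-\frac{c_m}{m+1}r^{m+1}\Phi' .
\]
Using $\mathcal L_m(r^{m+1}\Phi')=2(m+1)R^2\gamma(\Phi)r^m$, we find
\[
\mathcal L_mv_m=\hat f_m+\lambda\delta_{m1}\mathbf1_{\{r<1/2\}}\Phi',\qquad
v_m'(1)-\frac{\Phi''(1)}{\Phi'(1)}v_m(1)=\mu\tau\delta_{m0},\qquad v_m(1)=\frac{\mu c_m}{m+1}.
\]
Since $v_0(0)=v_0'(0)=0$, Gronwall's inequality bounds $\|v_0\|_{C^1}$, and hence $|\tau|$, by $C\int_0^1|\bar f|\,dr$. Now let $f=0$. Then $\tau=0$, and integrating \eqref{gs} with $m=1$ gives $\lambda=0$. As in (i), all the $v_m$ vanish. Hence $c_m=0$ and $\phi=0$.
\end{proof}

\subsection{The strip}
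For $\kappa>0$ let $\|f\|_{k,\kappa}=\sup_{m\in\mathbb Z}e^{\kappa|m|}\|f\|_{W^{k,p}(S\cap\{|x_1-m|<1\})}$. Let $X_0$ be the space of even functions vanishing on $\partial S$ with $\|\phi\|_{2,\kappa}<\infty$. Let $\PP_0$ denote bounded harmonic extension from $\{x_2=0\}$, with the Neumann condition on $\mathcal B$, and define
\[
L_0\phi=-\Delta\phi-\gamma'(U)\phi-2\gamma(U)\PP_0[-\partial_2\phi].
\]

\begin{lemma}\label{l:strip}
If $U$ is unidirectional, then for all small $\kappa>0$ the operator $L_0$ is an isomorphism from $X_0$ onto the even functions with $\|f\|_{0,\kappa}<\infty$.
\end{lemma}

\begin{proof}
Let $\xi$ be the decaying harmonic function with $\xi=0$ on $\mathcal B$ and $\partial_2\xi=-\partial_2\phi$ on $x_2=0$. Then $\partial_2\xi=\PP_0[-\partial_2\phi]$. The function $y=\phi/U'-\xi$ satisfies
\[
-\operatorname{div}(U'^2\nabla y)=U'L_0\phi,\qquad y=0\text{ on }\mathcal B,\qquad\partial_2y=0\text{ on }x_2=0 .
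\]
Conversely, $y$ determines $\xi$, which equals $-y$ on $\partial S$, and therefore $\phi$. The problems for $y$ and $\xi$ are coercive by Poincar\'e's inequality. They remain so after conjugation by $e^{2\kappa|x_1-m|}$ if $\kappa$ is small. Splitting the data into pieces supported in unit boxes and applying local $W^{2,p}$ estimates gives the weighted bounds.
\end{proof}

\section{Approximate solution}\label{s:app}
In Sections~\ref{s:app}--\ref{s:proof} we assume the hypotheses of Theorem~\ref{thm2} and fix $\kappa\le\frac12$ as in Lemma~\ref{l:strip}. Set
\begin{equation}\label{tj}
t_j=g(N+1-j),\quad0\le j\le N,\qquad\text{so that}\quad t_i\le(1+|i-j|)\,t_j .
\end{equation}
We assume that $t_0$ is small. All constants are independent of $g$, $N$, $j$ and the unknowns, and $o(\cdot)$ refers to $t_0\to0$.

Let $c_1=\frac12\min\mu^2$ and $c_2=2\max\mu^2$, the extrema being taken over the intervals of $\mathcal I$. The parameters of the construction are
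\[
a_j\in I_j,\qquad\eps_j\in J_j:=[c_1t_j,c_2t_j],\qquad1\le j\le N .
\]
Put $\mu_j=\mu(a_j)$, $\mu_0=1/\pi$ and $s_0=0$, and define $s_0<n_1<s_1<\dots<n_N<s_N$ by
\begin{equation}\label{pos}
n_j-s_{j-1}=\log(4\mu_{j-1}/\eps_j),\qquad s_j-n_j=\log(4\mu_j/\eps_j).
\end{equation}
The $j$th neck will lie at $s=n_j$ and the $j$th vortex at $s=s_j$. With $n_0=-\infty$ and $n_{N+1}=\infty$, the $j$th \emph{cell} is $\Sigma_j=\Sigma\cap\{n_j<s<n_{j+1}\}$. We also use $\Sigma_j'=\overline\Sigma\cap\{n_j-2\le s\le n_{j+1}+2\}$.

The functions
\[
f_0=-\frac{2i}\pi\arctan e^{-\zeta},\qquad f_j=i\tanh\frac{\zeta-s_j}2\quad(j\ge1)
\]
map $\Sigma$ conformally onto $S$ and $\D$, respectively. They send $\theta=\pi/2$ to the left half of the boundary, and
\[
f_0'=\frac i{\pi\cosh\zeta},\qquad f_j'=\frac{2ie^{\zeta-s_j}}{(1+e^{\zeta-s_j})^2}.
\]
We regard $z=x_1+ix_2=f_0(\zeta)$ and $w=f_j(\zeta)$ as other coordinates on $\Sigma$, and omit the compositions from the notation. The set $\Gamma=\partial\Sigma\cap\{s>0\}$ corresponds to $x_2=0$, with $s=\infty$ corresponding to $z=0$. The rest of $\partial\Sigma$ corresponds to the bed. Local derivatives and H\"older seminorms are taken in $\zeta$ for $s\ge1$ and in $z$ for $s\le2$. The weight $\varpi=e^{-\kappa|x_1|}$ exceeds $\frac34$ for $s\ge1$.

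The function $E=(1+e^{2\zeta})^{1/2}=-i/\sinh(\pi z/2)$ has positive real part. It is positive on the bed and imaginary on $\Gamma$. The derivative of the approximate conformal map is
\[
W=f_0'\prod_{j=1}^N\Bigl(\frac{1+e^{-n_j}E}{1+e^{-s_j}E}\Bigr)^2 .
\]
Note that $W/f_0'$ is holomorphic and nonzero at $z=0$. Put
\[
d_j=e^{n_j-s}+e^{s-n_{j+1}}\quad(j\ge1),\qquad d_0=e^{-n_1}|E|\le Ct_0e^{-|x_1|}/|z| .
\]
Each $d_j$ is bounded on $\Sigma_j'$. On $\Gamma$ let
\[
M_0=|f_0'|=\frac{\mu_0}{\sinh s},\qquad M_i=\mu_i|f_i'|=\frac{\mu_i}{\cosh(s-s_i)}\quad(i\ge1).
\]

\begin{lemma}\label{l:W}
We have
\begin{align}
W&=\mu_jf_j'\,(1+e^{n_j-\zeta})^2(1+e^{\zeta-n_{j+1}})^2(1+O(t_j))&&\text{in }\Sigma_j',\ j\ge1,\label{Wj}\\
W&=f_0'\,(1+e^{-n_1}E)^2(1+O(t_0d_0))&&\text{in }\Sigma_0'.\label{W0}
\end{align}
On $\Gamma\cap\Sigma_j'$, for $j\ge0$,
\begin{equation}\label{Msum}
\sum_iM_i=|W|(1+O(t_j\varpi)),\qquad\sum_{i\ne j}(1+|i-j|)\frac{M_i}{M_j}\le C(d_j^2+t_j^2\varpi).
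\end{equation}
The local first derivatives of the relative errors and of the quotients $M_i/M_j$ obey the same bounds.
\end{lemma}

\begin{proof}
Let $j\ge1$, and let $c$ range over the numbers $n_i$ and $s_i$, $i\ge1$. For $s\ge1$ we have $E=e^\zeta+O(e^{-s})$ and $f_0'=2i\mu_0e^{-\zeta}(1+O(e^{-2s}))$. As $|1+e^{\zeta-c}|\ge1$, replacing $1+e^{-c}E$ by $1+e^{\zeta-c}$ causes a relative error $O(e^{-s-c})$. In turn, $1+e^{\zeta-c}$ equals $e^{\zeta-c}(1+O(e^{c-s}))$ for $c\le s_{j-1}$, and $1+O(e^{s-c})$ for $c\ge s_{j+1}$. By \eqref{pos} these errors are dominated by geometric series with sum $O(t_j)$ in $\Sigma_j'$. This gives \eqref{Wj} with the constant
\[
\mu_0\exp\Bigl(s_j-2n_j+2\sum_{1\le i<j}(s_i-n_i)\Bigr).
\]
This constant equals $\mu_j$ by induction, because $s_{j-1}+s_j-2n_j=\log(\mu_j/\mu_{j-1})$. In $\Sigma_0'$ the factors with $c\ge s_1$ contribute $1+O(e^{-s_1}|E|)$, which gives \eqref{W0}.

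On $\Gamma\cap\Sigma_j'$ with $j\ge1$, \eqref{pos} yields
\[
M_{j-1}/M_j=e^{2(n_j-s)}+O(t_j^2),\qquad M_{j+1}/M_j=e^{2(s-n_{j+1})}+O(t_j^2),
\]
the second formula being absent if $j=N$. On $\Gamma\cap\Sigma_0'$ it yields $M_1/M_0=d_0^2(1+O(t_0^2))$. The more distant $M_i$ decrease successively by factors $O(t_i^2)$. Since $e^\zeta$ and $E$ are imaginary on $\Gamma$, comparison with \eqref{Wj} and \eqref{W0} gives \eqref{Msum}. All the series can be differentiated term by term.
\end{proof}

\section{Setting up the problem}\label{s:set}
Let $\KK$ be the set of all $\bigl(\phi_0,k,(\phi_j,\tau_j,a_j,\eps_j)_{j=1}^N\bigr)$ such that $\phi_0\in X_0$, $k\in L^\infty(0,\infty)$, $\phi_j\in X$, $\tau_j\in\R$, $a_j\in I_j$, $\eps_j\in J_j$, and
\[
\|\phi_0\|_{2,\kappa}\le t_0^\beta,\qquad\|\phi_j\|_{W^{2,p}}+|\tau_j|\le t_j^\beta,\qquad|k(s)|\le2\varpi(s+i\pi/2).
\]
With the $C^1$ topology for the $\phi_j$ and the weak-$*$ topology for $k$, the set $\KK$ is compact, convex and metrizable. To each element of $\KK$ we associate a stream function and a holomorphic map.

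The stream function is
\[
\psi=\sum_{j=0}^N\psi_j\circ f_j,\qquad\psi_0=U+\phi_0,\qquad\psi_j=\Phi_{a_j}+\phi_j .
\]
It vanishes on $\Gamma$ and equals $U(-1)$ on the bed. Its inward normal derivative on $\Gamma$ is
\[
M=\sum_jM_j(1+\ell_j),\qquad\ell_0=-\partial_2\phi_0,\qquad\ell_j=-\partial_r\phi_j/\mu_j .
\]
The $C^\alpha$ norm of $\ell_j$ is $O(t_j^\beta)$, and $\ell_0$ also carries the weight $\varpi$.

The unknown $k$ encodes the height of the surface. On $\Gamma$ let
\[
Y(s)=\int_0^sk\,|W|\,ds',\qquad h=-\tfrac12\log(1-2gY),\qquad h_j=h(s_j).
\]
By Lemma~\ref{l:W}, each cell contributes a bounded amount to $\int\varpi|W|\,ds$. Hence $h_0=0$, $|h|\le Ct_0$, and $h-h_j$ and its local derivative are $O(g\varpi)$ on $\Gamma\cap\Sigma_j'$.

Let $H$ be the holomorphic function which is real for $\theta=0$ and satisfies
\[
\Re H=\PP_0\bigl[h+\log(M/|W|)\bigr].
\]
It is real on the bed. Define $Z$ by
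\[
Z'=We^H,\qquad Z(-\infty)=-i .
\]
Then $Z$ maps $\{\theta=0\}$ into the vertical axis and the bed into $\mathcal B$. As a function of $z$ it is $C^{1,\alpha}$ in $\overline S$, with nonvanishing derivative. By construction,
\begin{equation}\label{bern}
M^2=(1-2gY)|Z'|^2\quad\text{on }\Gamma .
\end{equation}
So $\Psi=\psi\circ Z^{-1}$ will solve \eqref{ww} provided that $Z$ is injective, $Y=\Im Z$ on $\Gamma$, and
\begin{equation}\label{pde}
-\Delta_\zeta\psi=|Z'|^2\gamma(\psi)\quad\text{in }\Sigma .
\end{equation}

\begin{lemma}\label{l:H}
For $0\le j\le N$,
\begin{equation}\label{Hb}
\Re H=h_j+\ell_j+O(t_j\varpi+t_j^\beta d_j^2)\quad\text{on }\Gamma\cap\Sigma_j' .
\end{equation}
In $\overline{\Sigma_j}$, both $H-h_j$ and its local $C^\alpha$ seminorm are $O(t_j^\beta\varpi)$.
\end{lemma}

\begin{proof}
By \eqref{tj} and \eqref{Msum}, $M/\sum M_i=1+\ell_j+O(t_j^\beta(d_j^2+t_j^2\varpi))$. Since $\ell_j^2=O(t_j\varpi)$, this gives \eqref{Hb}. In the same way, the local $C^\alpha$ seminorm of $\Re H|_\Gamma$ is $O(t_j^\beta\varpi)$ on $\Sigma_j'$.

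In particular $|\Re H|\le Ct_0^\beta\varpi$ on all of $\Gamma$. The barriers $e^{\pm\kappa x_1}\cos\kappa(x_2+1)$ extend this bound to $\Sigma$.

Let $j\ge1$ and $s^*\in[n_j-2,n_{j+1}+2]$. By \eqref{tj} and what has just been proved, $|\Re H-h_j|\le Ct_j^\beta(1+|s-s^*|)$ on the boundary of $\Sigma\cap\{s>1\}$. The barrier $\cosh\frac{s-s^*}2\cos\frac\theta2$ gives $|\Re H-h_j|\le Ct_j^\beta$ at $s=s^*$.

The local H\"older estimate for conjugate harmonic functions now bounds the seminorm of $H$. The bound on $\Im H$ follows, because $\Im H$ vanishes on $\{\theta=0\}$ and on the bed.
\end{proof}

We distribute the right side of \eqref{pde} among the cells by setting
\[
\omega_j=\mathbf1_{\Sigma_j}|Z'/f_j'|^2\gamma(\psi).
\]
Then \eqref{pde} holds if $-\Delta\psi_j=\omega_j$ for every $j$, in $S$ for $j=0$ and in $\D$ for $j\ge1$. Introduce the harmonic functions
\[
\rho_0=\log|Z'/f_0'|-\PP_0\ell_0,\qquad\rho_j=\log|Z'/(\mu_jf_j')|-\PP\ell_j\quad(j\ge1).
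\]
Let $\rho_j^*$ be the value of $\rho_j$ at $w=0$, that is, at $\zeta=s_j$, and put
\begin{equation}\label{Kj}
K_j=q(a_j)^{-2}e^{2\tau_j-2\rho_j^*}.
\end{equation}
We shall first solve the modified system
\begin{equation}\label{mod}
-\Delta\psi_0=\omega_0,\qquad-\Delta\psi_j=K_j\omega_j+\lambda_j\Xi_{a_j}\quad(j\ge1),
\end{equation}
and use $a_j$ and $\eps_j$ to achieve $K_j=1$ and $\lambda_j=0$. The system \eqref{mod} reads $L_0\phi_0=\RR_0$ and $L_{a_j}(\phi_j,\tau_j,\lambda_j)=\RR_j$, where
\begin{align*}
\RR_0&=\omega_0-\gamma(U)(1+2\PP_0\ell_0)-\gamma'(U)\phi_0,\\
\RR_j&=K_j\omega_j-R(a_j)^2\bigl[\gamma(\Phi_{a_j})(1+2\tau_j+2\PP\ell_j)+\gamma'(\Phi_{a_j})\phi_j\bigr].
\end{align*}

\section{Estimate of the error}\label{s:err}
The estimates of this section hold for every element of $\KK$. Put
\[
\delta_0=\varpi\min\{1,\,t_0+t_0/|z|\},\qquad\delta_j=\min\{1,\,t_j/\operatorname{dist}(w,\{\pm i\})\}\quad(j\ge1).
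\]
Since $e^{s_j-s}=|w-i|/|w+i|$, we have
\begin{equation}\label{delta}
t_j\varpi+d_j/\varpi\le C\delta_j\ \text{ in }\Sigma_j,\qquad\delta_j\ge c\ \text{ outside }\Sigma_j .
\end{equation}
Moreover $\|\delta_0\|_{0,\kappa}\le Ct_0^{2/p}$ and $\|\delta_j\|_{L^p}\le Ct_j^{2/p}$.

\begin{lemma}\label{l:rho}
In $\Sigma_j$ we have $|\rho_j-h_j|\le C\delta_j$. If $Y\ge-Ct_0^\beta$, then $\rho_j^*\ge ct_j$ for all $j\ge1$.
\end{lemma}

\begin{proof}
By \eqref{Wj}, \eqref{W0} and \eqref{delta}, the first claim reduces to a bound on $v=\Re H-h_j-\PP\ell_j$, with $\PP_0$ in place of $\PP$ if $j=0$. This function is bounded and harmonic. It is $O(t_j^\beta)$ at the ends $s=n_j,n_{j+1}$ of the cell, and it is estimated on $\Gamma$ by \eqref{Hb}. Compare it with multiples of
\[
t_j+t_j^\beta\Re\bigl(e^{(n_j-\zeta)/2}+e^{(\zeta-n_{j+1})/2}\bigr)\quad(j\ge1),\qquad
t_0e^{\pm\kappa x_1}\cos\kappa(x_2+1)+t_0^\beta\Re(e^{-n_1}E)^{1/2}\quad(j=0).
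\]
The latter barriers satisfy the Neumann condition on the bed. Since $\beta>\frac12$, we obtain
\[
|v|\le C(t_j\varpi+t_j^\beta d_j^{1/2})\le C(t_j\varpi+d_j/\varpi)\le C\delta_j .
\]

Now let $Y\ge-Ct_0^\beta$ and $j\ge1$. Since $M\ge M_j(1+\ell_j)$, on $\Gamma$ we have
\[
\rho_j=h+\log(M/M_j)-\ell_j\ge h+\log(1+\ell_j)-\ell_j\ge-C(gt_0^\beta+t_j^{2\beta})=-o(t_j).
\]
At the finite ends of the cell, $\rho_j=2\log|1+e^{i\theta}|+o(1)\ge\frac12$ by \eqref{Wj} and Lemma~\ref{l:H}. The maximum principle gives $\rho_j\ge\frac12e^{n_j-s}\cos\theta-o(t_j)$ in $\Sigma_j$. At $\zeta=s_j$ the right side is $\eps_j/(8\mu_j)-o(t_j)$.
\end{proof}

\begin{lemma}\label{l:err}
We have $\|\RR_0\|_{0,\kappa}\le Ct_0^{2/p}$. For $j\ge1$,
\[
\|\RR_j\|_{L^p}\le Ct_j^{2/p},\qquad\int_0^1|\overline{\RR_j}|\,dr=o(t_j).
\]
\end{lemma}

\begin{proof}
We have $|\psi_i|\le Ce^{-|s-s_i|}\cos\theta$ for $i\ge1$, and also for $i=0$ when $s\ge1$. Together with $\Re e^\zeta\le|E|$, this gives $|\psi-\psi_j|\le Ct_jd_j$ in $\Sigma_j$.

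Let $j\ge1$. In $\Sigma_j$,
\[
K_j\omega_j=R(a_j)^2\exp\bigl(2\tau_j+2\PP\ell_j+2(\rho_j-\rho_j^*)\bigr)\gamma(\psi),
\]
and $|\rho_j-\rho_j^*|\le C\delta_j$ by Lemma~\ref{l:rho}. Taylor expansion therefore yields
\begin{equation}\label{Rexp}
\RR_j=2R(a_j)^2\gamma(\Phi_{a_j})(\rho_j-\rho_j^*)+O\bigl(\delta_j^2+t_j^{(1+\sigma)\beta}\bigr)\quad\text{in }\Sigma_j .
\end{equation}
Outside $\Sigma_j$ the function $\RR_j$ is bounded. By \eqref{delta}, $|\RR_j|\le C\delta_j$ everywhere. The same expansion of $\omega_0=\mathbf1_{\Sigma_0}e^{2\PP_0\ell_0+2\rho_0}\gamma(\psi)$ gives $|\RR_0|\le C\delta_0$. The norm bounds follow.

The circles $|w|=r$ with $r\le1-Ct_j$ lie in the cell. On them the first term of \eqref{Rexp} has mean zero, because $\rho_j$ is harmonic. Hence
\[
\int_0^1|\overline{\RR_j}|\,dr\le Ct_j^{(1+\sigma)\beta}+C\int_0^1\overline{\delta_j^2}\,dr+C\int_{1-Ct_j}^1\overline{\delta_j}\,dr\le Ct_j^{(1+\sigma)\beta}+Ct_j^2|\log t_j| .\qedhere
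\]
\end{proof}

We define the force across the $j$th neck, and the area above it, by
\[
F_j=\int_{-\pi/2}^{\pi/2}\Im\Bigl[\frac{2(\partial_\zeta\psi)^2}{Z'}+\Bigl(\frac12-g\Im Z-G(\psi)\Bigr)Z'\Bigr]_{s=n_j}d\theta,\qquad A_j=\iint_{\Sigma\cap\{s>n_j\}}|Z'|^2\,ds\,d\theta .
\]

\begin{lemma}\label{l:neck}
For $j\ge1$ and $\zeta-n_j$ in a fixed bounded set,
\begin{equation}\label{neck}
Z'=i\eps_j\bigl(1+\cosh(\zeta-n_j)+O(t_0^\beta)\bigr),\qquad\partial_\zeta\psi=\tfrac12\eps_j\bigl(\sinh(\zeta-n_j)+O(t_0^\beta)\bigr).
\end{equation}
Moreover $F_j=\pi\eps_j(1+O(t_0^\beta))$ and $A_j=\pi\sum_{i\ge j}\mu_i^2\,(1+O(t_0^\beta))$.
\end{lemma}

\begin{proof}
In this region \eqref{pos} gives $\mu_jf_j'=\frac i2\eps_je^{\zeta-n_j}(1+O(t_j))$. Likewise $\mu_{j-1}f_{j-1}'$, or $f_0'$ if $j=1$, equals $\frac i2\eps_je^{n_j-\zeta}(1+O(t_j))$. The expansion of $Z'$ now follows from Lemmas~\ref{l:W} and~\ref{l:H}.

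Near $w=-i$ we have $\nabla\psi_j=(0,\mu_j)+O(t_j^\beta)$. So $\psi_j$ contributes $\frac14\eps_j(e^{\zeta-n_j}+O(t_0^\beta))$ to $\partial_\zeta\psi$. Similarly $\psi_{j-1}$ contributes $-\frac14\eps_j(e^{n_j-\zeta}+O(t_0^\beta))$, and the other terms contribute $O(t_j^3)$. This proves \eqref{neck}.

On $s=n_j$ we have $g|\Im Z|+|G(\psi)|\le Ct_0$. Thus the bracket in $F_j$ is $i\eps_j(1+O(t_0^\beta))$, by the identity $1+\cosh\zeta-\sinh^2\zeta/(1+\cosh\zeta)=2$. Finally, the $i$th cell contributes $\mu_i^2\int_{f_i(\Sigma_i)}e^{2\PP\ell_i+2\rho_i}$ to $A_j$, and this equals $\pi\mu_i^2(1+O(t_0^\beta))$ by Lemma~\ref{l:rho}.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{s:proof}

\subsection{Avoiding self-intersection}
\begin{lemma}\label{l:inj}
For every element of $\KK$, the map $Z$ is injective on $\overline S$, and $\Im Z\ge-Ct_0^\beta$ on $\Gamma$.
\end{lemma}

\begin{proof}
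Consider the left half $\Lambda(s)=Z(s+i\pi/2)$, $s>0$, of the surface. Since $dZ/dz\to1$ as $|x_1|\to\infty$, we have $\Im\Lambda(0+)=0$. The tangent angle of $\Lambda$ is $\vartheta=\vartheta_*+\Im H$, where
\[
\vartheta_*=\arg W=\sum_j\int_{n_j}^{s_j}\sech(\log|E|-c)\,dc\in(0,\pi),\qquad|E|=\sqrt{e^{2s}-1}.
\]
The number $\pi-\vartheta_*$ is the integral of the same function over the complementary intervals.

Every $s\le s_N+1$ in a cell $\Sigma_j$, $j\ge1$, is within $\frac12|\log t_j|+C$ of one of the points $n_i$, $s_i$. Therefore $\sin\vartheta_*\ge c\sqrt{t_j}$ there. Since $|\Im H|\le Ct_j^\beta$ and $\beta>\frac12$,
\begin{equation}\label{ang}
c\sqrt{t_j}\le\vartheta\le\pi-c\sqrt{t_j}\quad\text{for }n_j\le s\le\min\{n_{j+1},s_N+1\}.
\end{equation}
For $s\le n_1$ and for $s\ge s_N$ we have $-Ct_0^\beta\varpi\le\vartheta\le\frac\pi2+o(1)$. Consequently the height $\Im\Lambda$ has the following properties:
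\begin{itemize}
\item it is strictly increasing on $[n_1,s_N+1]$;
\item it gains at least $c$ on each of the intervals $[s_j-1,s_j]$ and $[s_j,s_j+1]$;
\item its total decrease is $O(t_0^\beta)$.
\end{itemize}
This proves the lower bound on $\Im Z$. It also shows that $\Im\Lambda(s)<\Im\Lambda(s')$ whenever $s<s'$, $s<s_N$ and $s'>s_1$. On each of $(0,s_1]$ and $[s_N,\infty]$ the angle $\vartheta$ stays in an interval of length less than $\pi$, so $\Lambda$ is injective there too. Thus $\Lambda$ is a simple curve.

The bounded harmonic function $\arg(W/i)$ vanishes for $\theta=0$. For $\theta=\pi/2$ it equals $\vartheta_*-\pi/2$ or $\pi/2$. Hence $|\arg(W/i)|\le\theta$ for $0\le\theta\le\pi/2$. For $s\ge1$, Lemma~\ref{l:W} shows that $|W|$ is comparable to $|W(s+i\pi/2)|$ along each cross-section. Therefore
\begin{equation}\label{left}
\Re\Lambda(s)=-\int_0^{\pi/2}\Im Z'(s+i\theta)\,d\theta\le-c\,|W(s+i\pi/2)|\qquad(s\ge1).
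\end{equation}
On $(0,1]$ the function $\Re\Lambda$ is increasing. So $\Lambda$ meets its mirror image only at $s=\infty$, and the whole surface is a simple curve above $\mathcal B$.

The bed is mapped monotonically onto $\mathcal B$, and $dZ/dz\to1$ at infinity. Thus $Z$ is injective on the boundary of $S\cap\{|x_1|<L\}$ for all large $L$. By the argument principle it is injective on $\overline S$.
\end{proof}

\subsection{Solving the problem}
Let $\pi_J$ be the nearest-point projection onto an interval $J$, and let $a_j^\pm$ be the endpoints of $I_j$. Define a map on $\KK$ by
\begin{gather*}
\phi_0\mapsto L_0^{-1}\RR_0,\qquad(\phi_j,\tau_j)\mapsto\text{the first two components of }L_{a_j}^{-1}\RR_j,\qquad k\mapsto\frac{\Im Z'}{|W|}\Big|_{\theta=\pi/2},\\
a_j\mapsto\pi_{I_j}\bigl(a_j+(K_j-1)(a_j^+-a_j^-)\bigr),\qquad\eps_j\mapsto\pi_{J_j}(\eps_j+gA_j-F_j).
\end{gather*}

This map sends $\KK$ into itself. Indeed, by Lemmas~\ref{l:disk}, \ref{l:strip} and~\ref{l:err}, the new $\phi_j$ and $\tau_j$ have norm at most $Ct_j^{2/p}\le t_j^\beta$. For $s\ge1$ the new $|k|$ is at most $e^{\Re H}\le2\varpi$. For $s\le1$ it is at most $C|\vartheta|\le Ct_0^\beta\varpi$.

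The map is also continuous. Along a convergent sequence in $\KK$ the functions $Y$ converge boundedly. Hence the functions $H$ converge pointwise and, by Lemma~\ref{l:H}, locally uniformly up to $\Gamma$. Dominated convergence then applies to $F_j$, $A_j$ and $\RR_j$. For $\RR_0$ we use Lemma~\ref{l:strip} with exponent $\kappa/2$.

The Schauder--Tychonoff theorem provides a fixed point. It solves \eqref{mod} for some numbers $\lambda_j$, and it satisfies $Y=\Im Z$ on $\Gamma$. We claim that $K_j=1$ and $\lambda_j=0$.

\medskip\noindent\emph{The parameters $a_j$.}
Lemmas~\ref{l:disk}(ii) and~\ref{l:err} give $\tau_j=o(t_j)$. Lemmas~\ref{l:inj} and~\ref{l:rho} give $ct_j\le\rho_j^*\le Ct_0$. By \eqref{Kj},
\begin{equation}\label{key}
1-Ct_0\le K_jq(a_j)^2<1 .
\end{equation}
Thus $K_j>1$ if $a_j=a_j^-$, and $K_j<1$ if $a_j=a_j^+$. In either case the map would move $a_j$ away from that endpoint. So $a_j$ is an interior point of $I_j$, and $K_j=1$. Now \eqref{key} gives the bounds on $q(a_j)$ stated in the theorem.

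\medskip\noindent\emph{The parameters $\eps_j$.}
By Lemma~\ref{l:neck} and the choice of $c_1$ and $c_2$, the quantity $gA_j-F_j$ is positive if $\eps_j=c_1t_j$ and negative if $\eps_j=c_2t_j$. Therefore $F_j=gA_j$ for all $j$. As $\mu_i=R(a_i)(1+O(t_0))$, this proves \eqref{sizes}.

Let $\Omega=Z(\Sigma)$ and $\Psi=\psi\circ Z^{-1}$. In the physical plane consider the form
\[
\Upsilon=\Psi_{x_1}\Psi_{x_2}\,dx_2+\Bigl(\tfrac12(\Psi_{x_1}^2-\Psi_{x_2}^2)+\tfrac12-gx_2-G(\Psi)\Bigr)dx_1 .
\]
By \eqref{bern} it vanishes along the free surface. Its integral from left to right across $Z(\{s=n_j\})$ is $F_j$, and
\[
d\Upsilon=\bigl((\Delta\Psi+\gamma(\Psi))\Psi_{x_2}+g\bigr)\,dx_1\wedge dx_2 .
\]
Put $F_{N+1}=A_{N+1}=0$. Stokes' theorem on $Z(\Sigma_j)$, together with \eqref{mod} and $K_j=1$, gives
\[
F_j-F_{j+1}=g(A_j-A_{j+1})-\lambda_j\int_\D\Xi_{a_j}\,\Psi_{x_2}\circ Z\circ f_j^{-1}.
\]
On the support of $\Xi_{a_j}$ we have $\Psi_{x_2}=\mu_j^{-1}\partial_2\Phi_{a_j}+o(1)$, so the integral is positive. Hence $\lambda_j=0$, and \eqref{pde} holds.

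\subsection{Regularity and shape}
The right side of \eqref{pde} is $C^\alpha$, so $\psi\in C^{2,\alpha}$ by Schauder theory. Then \eqref{bern} shows that $\log|Z'|$ is $C^{1,\alpha}$ on $\Gamma$, and so $Z\in C^{2,\alpha}$. Away from the necks these bounds are uniform in the coordinates $z$ and $w$. By Lemmas~\ref{l:W} and~\ref{l:H},
\[
dZ/dz=1+O(t_0^\beta\varpi+\delta_0)\ \text{ in }\Sigma_0,\qquad dZ/dw=R(a_j)+O(t_0^\beta+\delta_j)\ \text{ in }\Sigma_j .
\]
Also $\psi-U=O(t_0^\beta\varpi)$ in $\Sigma_0$, and $\psi-\Phi_{a_j}=O(t_0^\beta)$ in $\Sigma_j$. Integration and interpolation give the conditions at infinity and the convergence of the pieces.

Take $Z(n_j)$ as the center of the $j$th neck. By \eqref{neck}, the rescaled image of $\{|s-n_j|\le T\}$ converges to the corresponding part of the hairpin, and the stream function converges with it. It remains to see that no other part of the surface comes near. For $\max\{1,s_{j-1}\}\le s\le s_j$, \eqref{left} and \eqref{Msum} give $|\Re\Lambda(s)|\ge c\eps_j\cosh(s-n_j)$. For $s\le1$ we have $|\Re\Lambda(s)|\ge c$. For all other $s$, the height of $\Lambda(s)$ differs from that of the neck by at least $c$. This completes the proof of Theorem~\ref{thm2}.\qed

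\section{Proof of Theorem~\ref{thm1}}\label{s:nec}
Suppose that (c) holds. Then each $a_j$ is the endpoint $a^+$ of arbitrarily short admissible intervals. Applying Theorem~\ref{thm2} to a sequence of such intervals and making a diagonal choice gives (a). Clearly (a) implies (b).

For the rest of the section we assume (b) and prove (c). The main point is that a neck acts on each adjacent piece as a point source of a definite sign.

\subsection{The effect of a neck}
Fix $j$. If $j=0$, let $\Theta_n=U(x_2)$ and $q_n=1$. If $j\ge1$, then $\Psi_n$ has a critical point $C_{j,n}\to C_j$, because $V_{a_j}''(0)<0$. In that case let
\[
a_{j,n}=\Psi_n(C_{j,n}),\qquad\Theta_n=V_{a_{j,n}}(|x-C_{j,n}|),\qquad q_n=q(a_{j,n}).
\]
Let $\Theta=\lim\Theta_n$ and $u_n=\Psi_n-\Theta_n$. Near the zero level of $\Theta_n$ we can write $|\nabla\Theta_n|^2=q_n^2+2b_n\Theta_n$, with $b_n$ bounded in $C^1$. On the free surface $u_n=-\Theta_n$. Therefore
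\begin{equation}\label{un}
\Delta u_n+c_nu_n=0\ \text{ in }\Omega_n^j,\qquad\xi_n\cdot\nabla u_n+b_nu_n=\tfrac12(q_n^2-1)+g_nx_2\ \text{ on }\mathcal S_n\cap\partial\Omega_n^j,
\end{equation}
where $c_n\to\gamma'(\Theta)$ and $\xi_n=-\frac12\nabla(\Psi_n+\Theta_n)$. Away from the contact points, $\xi_n$ tends to the outer normal $\nu$ of $D_j$, and $b_n\to b:=\partial_\nu^2\Theta$. If $j=0$, then $u_n=0$ on $\mathcal B$. In that case $x_2=(1+o(1))u_n$ on the surface, so the boundary condition is homogeneous.

\begin{lemma}\label{l:low}
Suppose that $q_n\ge1$, and let $P$ be a contact point on $\partial D_j$. For all small $\delta>0$ the following holds. Let $\Lambda_n>0$ be an upper bound for $|u_n|$ on $\Omega_n^j\cap\{\delta/2\le|x-P|\le2\delta\}$, and assume $\Lambda_n\ge g_n$ if $j\ge1$. Then $u_n\ge-3\Lambda_n$ in $\Omega_n^j\cap B_\delta(P)$ for large $n$.
\end{lemma}

\begin{proof}
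Let $L=1/(4\delta)$, $t=(x-P)\cdot\nu(P)$ and $B=2+Lt-L^2t^2$. In $\overline{B_\delta(P)}$ we have $1\le B\le3$, $\partial_tB\ge L/2$ and $\Delta B=-2L^2$. Let $\tilde\Psi_n$ equal $\Psi_n$ on $\Omega_n^j$ and zero elsewhere. It is lower semicontinuous in this ball, since $\Psi_n\ge0$ on the cut by Definition~\ref{def}(i). Let $-m_n$ be the minimum of $(\tilde\Psi_n-\Theta_n)/B$ over the closed ball, attained at $x_n$.

Suppose that $m_n>\Lambda_n$ along a subsequence. Then $m_n\to0$ by Definition~\ref{def}(ii), and $\underline\Theta_n=\Theta_n-m_nB$ touches $\tilde\Psi_n$ from below at $x_n$. We exclude every possible position of $x_n$.

\emph{The circle $\partial B_\delta(P)$.} Here $\tilde\Psi_n-\Theta_n\ge-\Lambda_n>-m_nB$. Inside the piece this is the hypothesis. From a point outside it where $\Theta_n>0$, a short path along $\nabla\Theta_n$ leads to the free surface, where $\Theta_n=-u_n\le\Lambda_n$.

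\emph{The neck.} Let $P_n$ and $\eps_n$ be the center and size of the neck at $P$, and suppose that $|x_n-P_n|=O(\eps_n)$. Then $\underline\Theta_n(x_n)=\tilde\Psi_n(x_n)\ge0$, and $\nabla\underline\Theta_n\to-\nu(P)$ at this scale. The boundary of each half of the hairpin is unbounded in the vertical direction. So the free surface contains a point $P_n+\eps_ny$, with $y$ bounded and $-y\cdot\nu(P)$ large, at which $\underline\Theta_n>0=\tilde\Psi_n$. This is impossible. In particular $x_n$ does not lie on the cut.

\emph{The interior or exterior of the piece.} In the interior we would have $0\le\Delta(u_n+m_nB)=m_n(c_nB-2L^2)<0$ at $x_n$. In the exterior we would have $\nabla\underline\Theta_n(x_n)=0$, which is false.

\emph{The free surface.} Here $\Theta_n(x_n)=m_nB$, so $|\nabla\Theta_n|\ge q_n-Cm_n$ and
\[
|\nabla\underline\Theta_n(x_n)|\ge1+(L/4-C)m_n,
\]
with $C$ independent of $L$. On the other hand, touching from below implies
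\[
|\nabla\underline\Theta_n(x_n)|\le|\nabla\Psi_n(x_n)|=(1-2g_nx_2)^{1/2}\le1+Cm_n .
\]
The last step uses $g_n\le m_n$ if $j\ge1$, and $|x_2|\le Cm_n$ if $j=0$. For large $L$ the two inequalities are incompatible.
\end{proof}

We combine this lemma with two standard facts.

The first concerns uniformly oblique problems such as \eqref{un} on $C^2$ boundary portions, with bounded coefficients that are H\"older continuous in the boundary condition. Nonnegative solutions satisfy the Harnack inequality $\sup v\le C(\inf v+\|\text{data}\|_\infty)$ locally up to the boundary, and bounded solutions satisfy local $C^{1,\alpha}$ estimates \cite{Li}.

The second concerns positive solutions of a uniformly elliptic equation $\operatorname{div}(A\nabla v)=0$ in a punctured disk. Such a solution grows at most logarithmically at the center, and $-\operatorname{div}(A\nabla v)$ is a nonnegative multiple of the Dirac mass there \cite{Se65}. The same is true for a solution of a Robin problem which is bounded below near an isolated boundary singularity. To see this, subtract a suitable regular solution, divide by a positive local solution of the homogeneous problem, flatten the boundary conformally and reflect.

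Suppose now that $q_n\ge1$ and that
\[
\Lambda_n\ge\sup\{|u_n(x)|:x\in\Omega_n^j,\ |x-P_i|\ge\delta/2\text{ for all }i\},
\]
with $\Lambda_n\ge g_n+q_n-1$ if $j\ge1$. By Lemma~\ref{l:low} and the two facts above, a subsequence of $u_n/\Lambda_n$ converges locally in $C^1$, away from the contact points, to a weak solution $u$ of
\begin{equation}\label{lim}
\Delta u+\gamma'(\Theta)u=0\ \text{ in }D_j,\qquad\partial_\nu u+bu=\bar q+\bar gx_2+\sum_Pc_P\delta_P,\qquad c_P\ge0 .
\end{equation}
The sum is over the contact points on $\partial D_j$. If $j\ge1$, then $\bar q=\lim(q_n-1)/\Lambda_n\ge0$ and $\bar g=\lim g_n/\Lambda_n\ge0$. If $j=0$, the boundary condition holds on $x_2=0$ with $\bar q=\bar g=0$ and $b=-\gamma(0)$, and $u=0$ on $\mathcal B$.

\subsection{The disk}
Suppose that $a_j$ is a local minimum point of $q$. Then $q_n\ge1$ for large $n$. Let $\Lambda_n$ be the sum of $g_n+q_n-1$ and the supremum above. The limit then satisfies $(u,\bar q,\bar g)\ne(0,0,0)$.

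By the choice of $\Theta_n$ we have $u(C_j)=0$ and $\nabla u(C_j)=0$. The mean of $u$ over circles centered at $C_j$ solves a homogeneous ODE with zero initial data, so it vanishes. Testing \eqref{lim} with the constant function $1$ now gives
\[
\int_{\partial D_j}(\bar q+\bar gx_2)+\sum_Pc_P=0 .
\]
Since $x_2\ge0$ on $\partial D_j$, it follows that $\bar q=\bar g=c_P=0$. Then $u=0$ by Lemma~\ref{l:disk}(i), a contradiction.

\subsection{The strip}
Let $j=0$, and suppose that $U'(y_0)=0$ for some $y_0\in[-1,0)$. Let $\lambda_1(g)<\lambda_2(g)<\cdots$ be the eigenvalues of
\[
-\varphi''-\gamma'(U)\varphi=\lambda\varphi,\qquad\varphi(-1)=0,\qquad\varphi'(0)=(\gamma(0)+g)\varphi(0),
\]
with orthonormal eigenfunctions $\varphi_k$. Since $\varphi_k(0)\ne0$, the eigenvalues are strictly decreasing in $g$. The test function $U'\mathbf1_{(y_0,0)}$ shows that $\lambda_1(0)\le0$.

Choose $\kappa>0$ so that $\kappa^2$ is smaller than every positive $\lambda_k(0)$. For large $n$, no $\lambda_k(g_n)$ lies in $[0,\kappa^2]$. We write $\hat v_k(x_1)=\int_{-1}^0v\varphi_k\,dx_2$.

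\begin{lemma}\label{l:dec}
For each large $n$, the function $e^{\kappa|x_1|}u_n$ is bounded on $\Omega_n^0$.
\end{lemma}

\begin{proof}
We drop the index $n$ and consider $x_1\to+\infty$. By \eqref{ww}, the flow force
\[
\int_{-1}^{\eta(x_1)}\Bigl(\tfrac12(\Psi_{x_2}^2-\Psi_{x_1}^2)-G(\Psi)+\tfrac12-gx_2\Bigr)dx_2
\]
is constant for large $x_1$. Hence it equals its value for $U$. Substitute $\Psi=U+u$, and use $U'^2+2G(U)=1$ and $u=-U(\eta)$ on the surface. This gives
\begin{equation}\label{ff}
\int_{-1}^\eta\bigl(u_{x_2}^2-u_{x_1}^2-\gamma'(U)u^2\bigr)dx_2-(\gamma(0)+g)\,u(x_1,\eta)^2=o\Bigl(\sup_{x_2}u^2\Bigr).
\end{equation}

Let $m(t)=\sup_{x_1\ge t}|u|$, and suppose that $e^{\kappa t}m(t)$ is unbounded. Choose $T_l\to\infty$ at which this function attains a running maximum. Since $m\to0$, after increasing $T_l$ we may assume that the supremum $m(T_l)$ is attained on $x_1=T_l$.

By \eqref{un}, a subsequence of $u(x_1+T_l,x_2)/m(T_l)$ converges locally in $C^1$ to some $v\ne0$. The limit satisfies
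\[
|v|\le\max\{1,e^{-\kappa x_1}\},\qquad\hat v_k''=\lambda_k(g)\hat v_k\quad\text{on }\R .
\]
The growth bound forces $\hat v_k=0$ when $\lambda_k(g)>\kappa^2$, so only modes with $\lambda_k(g)<0$ remain. Passing to the limit in \eqref{ff} gives $\sum_k\bigl(\lambda_k(g)\hat v_k^2-(\hat v_k')^2\bigr)=0$. Hence $v=0$, a contradiction.
\end{proof}

Set
\[
\Lambda_n=\sup\{e^{\kappa|x_1|}|u_n(x)|:x\in\Omega_n^0,\ |x|\ge\delta/2\}.
\]
This is finite by Lemma~\ref{l:dec}. It is positive, since otherwise $\partial_{x_1}\Psi_n\equiv0$ by unique continuation. Choose points $x_n$ at which half of the supremum is exceeded.

These points stay bounded. Suppose instead that, say, their first coordinates tend to $+\infty$. Translating and normalizing $u_n$, we would obtain a limit $v\ne0$ on $S$ with $|v|\le Ce^{-\kappa x_1}$ and $\hat v_k''=\lambda_k(0)\hat v_k$. This is impossible, because $\kappa^2$ is not an eigenvalue.

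Therefore the limit $u$ in \eqref{lim} is nonzero. It decays exponentially, and
\[
-\hat u_k''+\lambda_k(0)\hat u_k=c_{P_1}\varphi_k(0)\,\delta_{x_1=0}.
\]
Since $\lambda_1(0)\le0$, the decay forces $\hat u_1=0$ on both half-lines, and so $c_{P_1}=0$. Every $\hat u_k$ is then a decaying solution of a homogeneous equation on $\R$. Thus $u=0$, a contradiction. This proves (c) and completes the proof of Theorem~\ref{thm1}.\qed

\end{document}
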